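# Aldous' spectral gap theorem for U(n), SO(n) and flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon and Puder conjectured that the block-Haar walk on U(n) defined by a weighted hypergraph has the same spectral gap as a two-particle Markov chain. We prove this for all weighted graphs, together with the analogous statement for Kac's walk on SO(n) with arbitrary rates. For every hypergraph, we show that the gap equals the smaller of the two-particle gap and the gap of the block shuffle on the symmetric group. Thus Caputo's conjecture implies the full Alon–Puder conjecture. We also determine the first Laplace eigenvalue of every invariant metric on every manifold of flags in $\mathbb R^n$ or $\mathbb C^n$.

## 1. Introduction

Let $G=\mathrm{SO}(n)$ and $\mathbb F=\mathbb R$, or $G=\mathrm U(n)$ and $\mathbb F=\mathbb C$. Put $\beta=\dim_{\mathbb R}\mathbb F$ and $\alpha=\beta/2$. We assume $n\ge3$, the case $n=2$ being elementary.

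For $B\subseteq[n]$, let $G_B\le G$ be the subgroup fixing every basis vector $e_i$ with $i\notin B$. A *weighted hypergraph* is a family of numbers $w_B\ge0$. It is a *weighted graph* if $w_B=0$ unless $|B|=2$. Using Haar probability measures, define
$$P_Bf(g)=\int_{G_B}f(gh)\,dh,\qquad L_w=\sum_B w_B(I-P_B).$$
Let $S_B$ be the average of all permutations supported in $B$, an element of the group algebra of the symmetric group $\mathfrak S_n$.

By *gap* we mean the bottom of the spectrum on the orthogonal complement of the constants. We compare four gaps.

- $\gamma_G(w)$ is the gap of $L_w$ on $L^2(G)$.
- $\gamma_{\mathrm{Sym}}(w)$ is the gap of $\sum w_B(I-S_B)$ on $L^2(\mathfrak S_n)$.
- $\gamma_1(w)$ is the gap of $\sum w_B(I-S_B)$ on $\mathbb C^n$.
- $\gamma_2(w)$ is the gap of $L_w$ on polynomials of degree at most two in $\eta_i=|g_{1i}|^2$, $i\in[n]$.

The number $\gamma_1$ is the gap of a one-particle random walk. The number $\gamma_2$ is the gap of the two-particle Kipnis–Marchioro–Presutti (KMP) chain, which has $\binom{n+1}2$ states [CQS, §1.1.2]. Both $\gamma_{\mathrm{Sym}}$ and $\gamma_2$ are at most $\gamma_1$.

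### Previous results

Caputo, Liggett and Richthammer proved Aldous' conjecture:

**Theorem [CLR].** *For every weighted graph, $\gamma_{\mathrm{Sym}}=\gamma_1$.*

Caputo conjectured the same identity for hypergraphs. It is known when $w_B$ depends only on $|B|$ [BC]. It is also known when there is a set $B_0$ such that every hyperedge satisfies $B\supseteq B_0$ and $|B\setminus B_0|\le2$ [AKP, Theorem 1.3], and in some further cases treated in [AKP].

Alon and Puder proposed the unitary analogue.

**Conjecture [AP, Conjecture 1.14].** *For every weighted hypergraph, $\gamma_{\mathrm U(n)}=\gamma_2$. Equivalently, the gap is attained in the representation of highest weight $(1,0,\dots,0,-1)$ or $(2,0,\dots,0,-2)$.*

They proved it when $w_B$ depends only on $|B|$, and when all hyperedges have size at least $n-1$. Caputo, Quattropani and Sau [CQS] proved that $\gamma_2$ is the gap on all functions of $\eta$. They explicitly left the statement on the whole group unaddressed. For Kac's walk on $\mathrm{SO}(n)$ with equal rates on the complete graph, the gap was found in [CCL, M].

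On flag manifolds, the first Laplace eigenvalue is known for normal metrics and for Kähler–Einstein metrics (see [PP]). There are also results for special families [GL, ByK] and in dimension three [La]. I know of no earlier formula covering all invariant metrics.

### New results

**Theorem A.** *For $G=\mathrm U(n)$ or $\mathrm{SO}(n)$ and every weighted hypergraph,*
$$\gamma_G(w)=\min\{\gamma_{\mathrm{Sym}}(w),\gamma_2(w)\}.$$
*The gap is always attained by an eigenfunction.*

Since $\gamma_2\le\gamma_1$, Theorem A and [CLR] give the following.

**Corollary B.** *For every weighted graph, $\gamma_G=\gamma_2$. In particular, the Alon–Puder conjecture holds for all weighted graphs. More generally, $\gamma_G=\gamma_2$ for every hypergraph satisfying Caputo's conjecture, including the families of [AKP].*

Combined with the two-particle estimates of [CQS, §1.2], this gives, on every weighted graph,
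$$\tfrac23\gamma_1\le\gamma_{\mathrm U(n)}\le\gamma_1,\qquad \tfrac12\gamma_1\le\gamma_{\mathrm{SO}(n)}\le\gamma_1.$$

We do not prove the Alon–Puder conjecture for all hypergraphs. By Theorem A, what remains of it is exactly the inequality $\gamma_{\mathrm{Sym}}\ge\gamma_2$ between two finite Markov chains, which would follow from Caputo's conjecture.

Now let $n=d_1+\dots+d_k$ with $k\ge2$, and let
$$\mathcal F=\mathrm O(n)\big/\textstyle\prod_p\mathrm O(d_p)\qquad\text{or}\qquad \mathcal F=\mathrm U(n)\big/\prod_p\mathrm U(d_p).$$
The off-diagonal blocks $\mathfrak m_{pq}$, $p<q$, of the Lie algebra are irreducible and pairwise inequivalent isotropy modules. Hence every $\mathrm O(n)$-invariant, respectively $\mathrm U(n)$-invariant, metric on $\mathcal F$ is obtained by multiplying $\frac12\operatorname{Re}\operatorname{tr}(Y^*Y')$ by a number $x_{pq}>0$ on each $\mathfrak m_{pq}$.

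**Theorem C.** *The first positive Laplace eigenvalue of this metric is*
$$\lambda_1(\mathcal F,x)=2\beta\min_{\substack{h\in\mathbb R^k\setminus\{0\}\\ \sum_p d_ph_p=0}}\ \frac{\sum_{p<q}d_pd_q\,x_{pq}^{-1}(h_p-h_q)^2}{\sum_pd_ph_p^2}.$$

### Method

Our starting point is Li's construction of matrix Dirichlet processes [Li]. She shows that arbitrarily weighted rotation generators on the unitary group descend to the matrices $Z_i=u_iu_i^*$ built from the columns $u_i$. There they preserve polynomial degree, and they descend further to the scalar simplex through $Z_i\mapsto(Z_i)_{11}$. We use this tower of quotients and show that the gap can be recovered from its bottom level.

The group $\mathfrak S_n$ acts on the middle level by permuting the $Z_i$. The block shuffle controls functions whose symmetric part vanishes. The new step is an equivariant contraction into the quadratic polynomials on the scalar simplex. It preserves the norm of a given symmetric part and does not increase the remaining energy terms.

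## 2. From the group to the simplex

### 2.1 The matrix simplex

Let $T$ be the diagonal subgroup of $G$, and put $Z_i(g)=ge_ie_i^*g^*$. This identifies $G/T$ with
$$X=\Big\{(Z_1,\dots,Z_n):\ Z_i\text{ rank-one orthogonal projections on }\mathbb F^n,\ \sum_i Z_i=I\Big\}.$$
Since $T$ normalizes $G_B$, the projection $P_B$ commutes with right translation by $T$. It therefore acts on $L^2(X)$.

A permutation $\sigma$ acts unitarily on $L^2(X)$ by permuting the $Z_i$. This action is right translation by a signed permutation matrix in $G$, which can be chosen in $G_B$ when $\sigma$ is supported in $B$. Consequently $P_B\le S_B$ on $L^2(X)$, and
$$Q_B:=S_B-P_B$$
is an orthogonal projection. We have $\sigma Q_B\sigma^{-1}=Q_{\sigma(B)}$. Operators attached to disjoint sets commute, and $P_BP_{B'}=P_B$ if $B'\subseteq B$. On $L^2(X)$,
$$L_w=\sum_Bw_B(I-S_B)+\sum_Bw_BQ_B. \tag{1}$$

For $\mathrm U(n)$, the next two lemmas are contained in [AP].

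**Lemma 1.** *On the orthogonal complement of $L^2(X)$ in $L^2(G)$, we have $L_w\ge\gamma_1(w)$.*

*Proof.* Consider the subspace on which $T$ acts by a character $\chi\ne1$. There $P_B=0$ whenever $\chi$ is nontrivial on $T\cap G_B$.

For $\mathrm U(n)$, choose $i$ such that $\chi$ is nontrivial on the $i$th circle, and put $D=\{i\}$. For $\mathrm{SO}(n)$, write $\chi(t)=\prod_{i\in D}t_i$ with $\emptyset\ne D\ne[n]$. In both cases $P_B=0$ if $B$ meets both $D$ and its complement. So $L_w$ is at least the total weight of these hyperedges. The test vector $\mathbf 1_D-|D|/n$ shows that $\gamma_1(w)$ is at most this weight. ∎

**Lemma 2.** *$L_w$ has a mean-zero eigenfunction with eigenvalue $\gamma_{\mathrm{Sym}}(w)$.*

*Proof.* For $\pi\in\mathfrak S_n$, put $f_\pi(g)=\det(g)^{-1}\prod_ig_{\pi(i),i}$. These functions are $T$-invariant. Evaluation at signed permutation matrices shows that they are linearly independent. Since $\sigma f_\pi=\operatorname{sgn}(\sigma)f_{\pi\sigma^{-1}}$, they span a copy of the regular representation.

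The function $S_Bf_\pi$ is a constant multiple of
$$\det(g)^{-1}\det(g_{\pi(B),B})\prod_{i\notin B}g_{\pi(i),i},$$
which is $G_B$-invariant. Thus $P_B=S_B$ on this copy. Its nontrivial components are orthogonal to the constants, and the lemma follows. ∎

### 2.2 Equivariant families

An *equivariant family* is a family of vectors $\phi_{ij}\in L^2(X)$, indexed by unordered pairs, with $\sigma\phi_{ij}=\phi_{\sigma(i)\sigma(j)}$. Its Gram matrix has three entries:
$$q=\|\phi_{12}\|^2,\qquad r=\langle\phi_{12},\phi_{13}\rangle,\qquad s=\langle\phi_{12},\phi_{34}\rangle.$$
They are real, because any two pairs are interchanged by a permutation.

Every such Gram matrix is scalar on each irreducible component of the permutation representation on pairs. The eigenvalues are those of the Johnson scheme:
$$\mu_0=q+2(n-2)r+\tbinom{n-2}2s,\qquad \mu_1=q+(n-4)r-(n-3)s,\qquad \mu_2=q-2r+s. \tag{2}$$
Here $\mu_0$ belongs to the constant vector. For $n=3$, omit $s$ and $\mu_2$.

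If $\phi_{ij}\in\operatorname{ran}Q_{ij}$ for all pairs, then
$$\sum_{\{i,j\}\subseteq B}\phi_{ij}\in\operatorname{ran}Q_B. \tag{3}$$
Indeed, the sum is fixed by $S_B$, and $P_B\phi_{ij}=P_BP_{ij}\phi_{ij}=0$.

### 2.3 Quadratic polynomials on the scalar simplex

The vector with entries $\eta_i=(Z_i)_{11}$ has the Dirichlet$(\alpha,\dots,\alpha)$ law. On functions of $\eta$, the operator $P_B$ redistributes $\eta(B)=\sum_{i\in B}\eta_i$ within $B$ according to a Dirichlet$(\alpha,\dots,\alpha)$ vector. So it preserves the space $\mathcal P_j$ of polynomials in $\eta$ of degree at most $j$.

Each element of $\mathcal P_2$ is uniquely a homogeneous quadratic form in $\eta$. Hence
$$W=\mathcal P_2\cap\mathcal P_1^\perp$$
has dimension $\binom n2$. It is invariant under $\mathfrak S_n$ and under all $P_B$. Put
$$\tau=1+\frac1\alpha,\qquad \theta=\frac1{2(1+\tau)},\qquad p_{ij}=\eta_i^2+\eta_j^2-2\tau\eta_i\eta_j.$$
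Thus $(\tau,\theta)=(3,\frac18)$ over $\mathbb R$, and $(\tau,\theta)=(2,\frac16)$ over $\mathbb C$.

**Lemma 3.** *The $p_{ij}$ form a basis of $W$. After division by $\|p_{12}\|^2$, their Gram eigenvalues are*
$$\mu_0^*=1+2(n-2)\theta,\qquad\mu_1^*=1+(n-4)\theta,\qquad\mu_2^*=1-2\theta.$$
*The space $Q_BW$ is spanned by $\sum_{\{i,j\}\subseteq B}p_{ij}$.*

*Proof.* If $U$ has the Beta$(\alpha,\alpha)$ law, then $\mathbb EU^2=\tau\,\mathbb EU(1-U)$. So $P_{ij}p_{ij}=0$ and $Q_{ij}p_{ij}=p_{ij}$. The projection $Q_{ij}$ kills every monomial of total degree at most one in $\eta_i,\eta_j$. In particular $p_{ij}\perp\mathcal P_1$.

The identity
$$\tfrac12(\eta_i^2+\eta_j^2)=\theta p_{ij}+\tau\theta(\eta_i+\eta_j)^2$$
gives
$$Q_{ij}\eta_i^2=\theta p_{ij}. \tag{4}$$
Thus $Q_{12}p_{13}=\theta p_{12}$ and $Q_{12}p_{34}=0$. The Gram entries are therefore proportional to $(1,\theta,0)$. Formula (2) gives the stated eigenvalues. They are positive, so the $p_{ij}$ form a basis.

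A quadratic form fixed by $S_B$ is a multiple of $\sum_{i\in B}\eta_i^2$ plus a polynomial in $\eta(B)$ and $(\eta_j)_{j\notin B}$. The latter is fixed by $P_B$. So $Q_B$ has rank at most one on $\mathcal P_2$. For $|B|\ge2$, (3) identifies its range. For $|B|\le1$, we have $Q_B=0$. ∎

## 3. The comparison theorem

Write $L_0^2$ for functions of mean zero.

**Theorem 4.** *Let $0\le a_B\le b_B$ for all $B$, and put*
$$A=\sum_Ba_B(I-S_B),\qquad \mathcal A=A+\sum_Bb_BQ_B.$$
*If $\lambda\le\gamma_{\mathrm{Sym}}(a)$ and $\mathcal A\ge\lambda$ on $W$, then $\mathcal A\ge\lambda$ on $L^2_0(X)$.*

By the Peter–Weyl theorem, $L^2_0(X)$ is an orthogonal sum of finite-dimensional spaces $H=V^T$. Here $V\subset L^2(G)$ is a nontrivial irreducible subrepresentation for right translation. All our operators preserve each $H$, so we fix one.

Let $H_0$ be the space of $\mathfrak S_n$-invariant vectors in $H$, and let $H_1$ be its orthogonal complement in $H$. Call $H$ *good* if every $v_0\in H_0$ can be written as $\sum_{i<j}\phi_{ij}$ for an equivariant family satisfying $\phi_{ij}\in Q_{ij}H$ and
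$$\frac{\mu_1}{\mu_1^*}\le\frac{\mu_0}{\mu_0^*},\qquad\frac{\mu_2}{\mu_2^*}\le\frac{\mu_0}{\mu_0^*}. \tag{5}$$

We first prove the theorem on good spaces. We then show that every $H$ is good, apart from some spaces for $n=4$ that can be treated directly.

### 3.1 The contraction

**Proposition 5.** *Under the hypotheses of Theorem 4, $\mathcal A\ge\lambda$ on every good $H$.*

*Proof.* Since $H_1$ has no invariant vector, $A-\lambda\ge0$ on $H_1$. Let $v=v_0+v_1\in H_0\oplus H_1$. We may assume $v_0\ne0$.

Choose a family $\phi_{ij}$ for $v_0$ as in the definition. Then $\mu_0=\|v_0\|^2/\binom n2>0$. Define an $\mathfrak S_n$-equivariant map
$$R:W\to H,\qquad Rp_{ij}=\|p_{12}\|\sqrt{\mu_0^*/\mu_0}\;\phi_{ij}.$$
By (5), $R$ is a contraction. It maps the invariant line of $W$ isometrically onto $\mathbb Cv_0$. Its adjoint $C=R^*$ is therefore an equivariant contraction with
$$\|Cv_0\|=\|v_0\|. \tag{6}$$

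By Lemma 3 and (3), $RQ_B=Q_BRQ_B$. Taking adjoints gives $Q_BC=Q_BCQ_B$, and hence
$$\|Q_BCv\|\le\|Q_Bv\|\qquad\text{for every }B. \tag{7}$$

On $H_1$, the operators $I-C^*C$ and $A-\lambda$ are positive semidefinite. They commute, since the first is equivariant and the second belongs to the group algebra. Their product is therefore positive semidefinite. As $AC=CA$, this says
$$\langle Cv_1,(A-\lambda)Cv_1\rangle\le\langle v_1,(A-\lambda)v_1\rangle. \tag{8}$$

Finally,
$$\langle v,(\mathcal A-\lambda)v\rangle=-\lambda\|v_0\|^2+\langle v_1,(A-\lambda)v_1\rangle+\sum_Bb_B\|Q_Bv\|^2.$$
The same identity holds for $Cv$, whose invariant part is $Cv_0$. By (6)–(8),
$$\langle v,(\mathcal A-\lambda)v\rangle\ge\langle Cv,(\mathcal A-\lambda)Cv\rangle\ge0.\qquad∎$$

### 3.2 A three-site inequality

The next argument follows the mean-field analyses of Carlen–Carvalho–Loss [CCL] and Caputo [C].

**Lemma 6.** *If $u\in H_0$, then $\langle Q_{12}u,Q_{13}u\rangle\ge\theta\|Q_{12}u\|^2$.*

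*Proof.* It suffices to prove the inequality for all symmetric $u\in L^2(X)$ when $n=3$. The general case follows by applying this to $h\mapsto u(gh)$ on $G_{\{1,2,3\}}$ and integrating over $g$.

For $n=3$, the projection $P_{23}$ is conditional expectation given $Z_1$, and similarly for the other pairs. On $L^2(\mathbb FP^2)$ define
$$K\psi(Z_1)=\mathbb E[\psi(Z_2)\mid Z_1].$$
This operator is self-adjoint and commutes with $G$, so it has an orthonormal eigenbasis. Each eigenspace is $G$-invariant. It therefore contains a nonzero function invariant under the stabilizer of $\mathbb Fe_1$, that is, a function of $\eta_1$.

On such functions, $K$ sends $\eta_1^j$ to $\frac{(\alpha)_j}{(2\alpha)_j}(1-\eta_1)^j$, where $(\cdot)_j$ is the rising factorial. Polynomials are dense, so the eigenvalues of $K$ are
$$\kappa_j=(-1)^j\frac{(\alpha)_j}{(2\alpha)_j},\qquad j\ge0.$$
We have $\kappa_0=1$ and $\kappa_j\le\kappa_2=\frac12-\theta$ for $j\ge1$.

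Let $J\psi=\sum_{i=1}^3\psi(Z_i)$. Then $J^*J=3(I+2K)$. On symmetric functions,
$$M:=Q_{12}+Q_{13}+Q_{23}=3I-\tfrac13JJ^*.$$
The spectrum of $M$ there lies in the closure of $\{3\}\cup\{2-2\kappa_j:j\ge0\}$, hence in $\{0\}\cup[1+2\theta,\infty)$. So $M^2\ge(1+2\theta)M$. By symmetry, this reads
$$3\|Q_{12}u\|^2+6\langle Q_{12}u,Q_{13}u\rangle\ge3(1+2\theta)\|Q_{12}u\|^2.\qquad∎$$

**Proposition 7.** *If $n\ne4$, every $H$ is good.*

*Proof.* The operator $M=\sum_{i<j}Q_{ij}$ preserves $H_0$. A vector of $H_0$ in its kernel is fixed by every $G_{\{i,j\}}$, hence by $G$, and so is zero. Thus $M$ is invertible on $H_0$.

Given $v_0\in H_0$, put $u=M^{-1}v_0$ and $\phi_{ij}=Q_{ij}u$. This is an equivariant family with sum $v_0$. By Lemma 6, $r=\theta q+\varepsilon$ with $\varepsilon\ge0$. For $n\ge5$ we also have $s=\|Q_{12}Q_{34}u\|^2\ge0$. Formula (2) gives
$$\frac{\mu_0}{\mu_0^*}=q+\frac{2(n-2)\varepsilon+\binom{n-2}2s}{1+2(n-2)\theta},$$
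$$\frac{\mu_1}{\mu_1^*}=q+\frac{(n-4)\varepsilon-(n-3)s}{1+(n-4)\theta},\qquad \frac{\mu_2}{\mu_2^*}=q+\frac{s-2\varepsilon}{1-2\theta}.$$

The first inequality in (5) holds because $t/(1+\theta t)$ is increasing for $t\ge-1$. The second is needed only for $n\ge5$. It holds because $\theta\le\frac16$, so that
$$\binom{n-2}2(1-2\theta)\ge\frac{(n-2)(n-3)}3\ge\frac{n+1}3\ge1+2(n-2)\theta.\qquad∎$$

### 3.3 The case n = 4

For each of the three perfect matchings $m=ij|kl$ of $[4]$, let $\Pi_m=P_{ij}P_{kl}$, acting on $H$. Put $M=\sum_m(I-\Pi_m)$.

**Lemma 8.** *At least one of the following holds.*

1. *$M\ge1+4\theta$ on $H$.*
2. *For each matching, $P_{ij}=P_{kl}=\Pi_m$ on $H$, and this is the projection onto the span of a unit vector $\xi_m$. Moreover $|\langle\xi_m,\xi_{m'}\rangle|\le\frac12$ for $m\ne m'$.*

*Proof.* As recalled below, $\Pi_m$ has rank at most one. If the rank is zero, then $M=3I$. Otherwise, choose unit vectors $\xi_m$ in the ranges. By symmetry, $\omega=|\langle\xi_m,\xi_{m'}\rangle|$ is the same for all $m\neq m'$. Their Gram matrix shows that $\|\sum_m\Pi_m\|\le1+2\omega$. So alternative 1 holds whenever $\omega\le\frac12-2\theta$. This threshold is $\frac16$ over $\mathbb C$ and $\frac14$ over $\mathbb R$.

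Let $\Lambda_j$ be the Legendre polynomials, with $\Lambda_j(1)=1$ and $\Lambda_j'(1)=j(j+1)/2$.

*Complex case.* We use the classical spherical functions of $\mathrm U(4)/(\mathrm U(2)\times\mathrm U(2))$ [BK]. The representation $V$ has a nonzero $\mathrm U(2)\times\mathrm U(2)$-fixed vector exactly when its highest weight is $(j,j',-j',-j)$ with $j\ge j'\ge0$. That vector is unique up to scale. The spherical function is proportional to
$$\frac{\Lambda_{j+1}(x)\Lambda_{j'}(y)-\Lambda_{j'}(x)\Lambda_{j+1}(y)}{x-y},$$
where $x,y$ are the cosines of twice the principal angles. It is normalized to equal $1$ at $(1,1)$.

The planes $\langle e_1,e_2\rangle$ and $\langle e_1,e_3\rangle$ correspond to $(x,y)=(1,-1)$. Hence
$$\omega=\frac{|(-1)^j+(-1)^{j'}|}{(j-j'+1)(j+j'+2)}.$$
If $j>j'$, then either $\omega=0$ or $j-j'\ge2$. In both cases $\omega\le\frac16$.

If $j=j'$, then $j\ge1$ and $\omega=1/(j+1)\le\frac12$. A Gelfand–Tsetlin pattern with top row $(j,j,-j,-j)$ has next row $(j,t,-j)$, and weight zero forces $t=0$. Invariance under $G_{\{1,2\}}$ forces the remaining rows to vanish. Thus $P_{12}$ has rank one on $H$, and so equals $\Pi_{12|34}$. By symmetry, alternative 2 holds.

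*Real case.* Identify $\mathbb R^4$ with the quaternions. The maps $z\mapsto\zeta z\zeta'^{-1}$ give the double cover $\mathrm{SU}(2)\times\mathrm{SU}(2)\to\mathrm{SO}(4)$. So $V$ is the tensor product of representations of spins $j$ and $j'$.

The groups $G_{\{1,2\}}$ and $G_{\{3,4\}}$ are the images of the circles $(e^{\mathbf it},e^{-\mathbf it})$ and $(e^{\mathbf it},e^{\mathbf it})$. For the other matchings, replace $\mathbf i$ by $\mathbf j$ or $\mathbf k$. A vector fixed by both circles exists only for integer spins. It is then the tensor product of the zero-weight vectors about the relevant axis. The three axes are orthogonal, so
$$\omega=|\Lambda_j(0)\Lambda_{j'}(0)|.$$
We have $|\Lambda_j(0)|\le\frac12$ for $j\ge1$. If both spins are positive, then $\omega\le\frac14$. Otherwise exactly one spin is zero, and $\omega\le\frac12$. In that case the two circles have the same image in $\mathrm{GL}(V)$, which gives alternative 2. ∎

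**Proposition 9.** *In alternative 1, $H$ is good. In alternative 2, $L_a\ge\gamma_1(a)$ on $H$ for every weighted hypergraph $a$.*

*Proof.* Assume alternative 1. Given $v_0\in H_0$, put $u=M^{-1}v_0\in H_0$ and
$$\phi_{ij}=Q_{ij}\big(I-\tfrac12Q_{kl}\big)u,\qquad\{i,j,k,l\}=[4].$$
Then $\phi_{ij}+\phi_{kl}=(I-\Pi_{ij|kl})u$, so this equivariant family sums to $v_0$. Its Gram entries satisfy
$$s=\tfrac14\|Q_{12}Q_{34}u\|^2\ge0,\qquad\langle u,Mu\rangle=6(q+s),\qquad\|Mu\|^2=6(q+s)+24r.$$
The inequality $M^2\ge(1+4\theta)M$ gives $r\ge\theta(q+s)$. By (2),
$$\mu_0\ge(q+s)\mu_0^*,\qquad\mu_1\le(q+s)\mu_1^*,\qquad\mu_2\le(q+s)\mu_2^*.$$
This proves (5).

Now assume alternative 2. If $|B|\ge3$, then $P_BH$ lies in each of the three distinct lines $\mathbb C\xi_m$, so $P_B=0$ on $H$. Put $t_m=a_{ij}+a_{kl}$, and number the matchings so that $t_1\ge t_2\ge t_3$. We have $\|\Pi_1+\Pi_2\|\le\frac32$ and $\|\Pi_1+\Pi_2+\Pi_3\|\le2$. Therefore
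$$\Big\|\sum_mt_m\Pi_m\Big\|\le(t_1-t_2)+\tfrac32(t_2-t_3)+2t_3=t_1+\tfrac12(t_2+t_3).$$
It follows that on $H$,
$$L_a\ge\tfrac12(t_2+t_3)+\sum_{|B|\ge3}a_B.$$
The right side is at least $\gamma_1(a)$. To see this, test with the vector equal to $1$ on one pair of the first matching and to $-1$ on the other. ∎

*Proof of Theorem 4.* Propositions 5, 7 and 9 cover every $H$ except those in alternative 2. On these, $b\ge a$ and (1) give
$$\mathcal A\ge L_a\ge\gamma_1(a)\ge\gamma_{\mathrm{Sym}}(a)\ge\lambda.\qquad∎$$

### 3.4 Proof of Theorem A

Let $\lambda=\min\{\gamma_{\mathrm{Sym}}(w),\gamma_2(w)\}$. Then $L_w\ge\lambda$ on $W$. By (1) and Theorem 4 with $a=b=w$, we have $L_w\ge\lambda$ on $L_0^2(X)$. Since $\lambda\le\gamma_1(w)$, Lemma 1 extends this to $L^2_0(G)$.

Conversely, $\gamma_2(w)$ is an eigenvalue on $L^2_0(G)$ by definition, and $\gamma_{\mathrm{Sym}}(w)$ is one by Lemma 2. ∎

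## 4. Diffusions and flag manifolds

For $i<j$, regard $Y_{ij,\epsilon}=\epsilon e_ie_j^*-\bar\epsilon e_je_i^*$ as a left-invariant vector field. Here $\epsilon=1$ over $\mathbb R$, and $\epsilon\in\{1,\sqrt{-1}\}$ over $\mathbb C$. For a weighted graph $c$, put
$$\Omega_{ij}=-\frac1{4\beta}\sum_\epsilon Y_{ij,\epsilon}^2,\qquad\Delta_c=\sum_{i<j}c_{ij}\Omega_{ij}.$$

**Theorem 10.** *For every weighted graph $c$, the gap of $\Delta_c$ on $L^2(X)$ is $\gamma_1(c)$.*

If all $Z_l$ with $l\ne i,j$ are fixed, the remaining fibre of $X$ is a sphere $S^\beta$, parametrized by $Z_i-Z_j$. The fields $Y_{ij,\epsilon}$ trace orthogonal geodesics of speed $2$ on this unit sphere. So $\beta\Omega_{ij}$ is its nonnegative Laplacian. On spherical harmonics of degree $\ell$,
$$\Omega_{ij}=\ell(\ell+\beta-1)/\beta.$$
This equals $1$ for $\ell=1$ and $1+\tau$ for $\ell=2$.

The transposition $(ij)$ is the antipodal map of the fibre. Thus $I-S_{ij}$ projects onto odd degrees, and $Q_{ij}$ projects onto positive even degrees. Therefore
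$$\Omega_{ij}\ge(I-S_{ij})+(1+\tau)Q_{ij}. \tag{9}$$
The two sides agree on $\mathcal P_2$, because $\eta$ is affine on each fibre.

We need to bound $\Delta_c$ on $W$. For $\alpha=1$ the required bound follows from Kim and Sau [KS], whose column decomposition we use below. The next lemma covers $\alpha=\frac12$ as well.

For $h\in\mathbb R^n$, write
$$\mathcal E(h)=\sum_{i<j}c_{ij}(h_i-h_j)^2,\qquad\Gamma_y(h)=\sum_{i\ne y}c_{iy}(h_i-h_y)^2.$$

**Lemma 11.** *Let $y\in[n]$ and $0\le t\le2$. If $\sum_ih_i+th_y=0$, then*
$$\mathcal E(h)+t\Gamma_y(h)\ge\gamma_1(c)\big(|h|^2+th_y^2\big).$$

*Proof.* The case $\gamma_1(c)=0$ is trivial, so rescale to $\gamma_1(c)=\frac12$. Adding a constant to $h$ leaves the left side unchanged. By the hypothesis, it can only increase the right side. It therefore suffices to prove the inequality when $\sum_ih_i=0$.

Let $\mathcal L$ be the matrix of $\mathcal E$, and let $N=\mathcal L-(I-\frac1n\mathbf 1\mathbf 1^{\mathsf T})$. Since $\|(I-S_{ij})h\|^2=\frac12(h_i-h_j)^2$, the normalization gives $N\ge0$. This settles $t=0$. The inequality is affine in $t$, so only $t=2$ remains.

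Put $\delta=\sum_{i\ne y}c_{iy}>0$. Then $N_{yy}\le\delta$ and $h_y=(\mathcal Lh)_y-(Nh)_y$. By Cauchy–Schwarz, $(\mathcal Lh)_y^2\le\delta\,\Gamma_y(h)$ and $(Nh)_y^2\le\delta\langle h,Nh\rangle$. Hence
$$2\langle h,Nh\rangle+2\Gamma_y(h)\ge h_y^2/\delta.$$
Minimizing over each $h_i$ with $i\ne y$ also gives
$$|h|^2+2\Gamma_y(h)\ge\Big(1+\sum_{i\ne y}\frac{2c_{iy}}{1+2c_{iy}}\Big)h_y^2\ge\Big(1+\frac{2\delta}{1+2\delta}\Big)h_y^2.$$
Add these inequalities and use $\langle h,Nh\rangle=\mathcal E(h)-|h|^2$. We obtain
$$2\mathcal E(h)+4\Gamma_y(h)-|h|^2\ge\Big(2+\frac1\delta-\frac1{1+2\delta}\Big)h_y^2\ge2h_y^2,$$
which is the claim for $t=2$. ∎

**Lemma 12.** *$\Delta_c\ge\gamma_1(c)$ on $W$.*

*Proof.* Write a real $f\in W$ as $\sum_{x,y}F_{xy}\eta_x\eta_y$ with $F$ symmetric. Every column satisfies
$$\sum_{x\ne y}F_{xy}+\tau F_{yy}=0, \tag{10}$$
since this holds for each $p_{ij}$.

By (4) and the equality case of (9), for $l\ne i,j$,
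$$\Omega_{ij}(\eta_i\eta_l)=\tfrac12(\eta_i-\eta_j)\eta_l,\qquad\Omega_{ij}\eta_i^2=\eta_i^2-\tau\eta_i\eta_j,\qquad\Omega_{ij}(2\eta_i\eta_j)=-p_{ij}.$$
Use the auxiliary inner product $[f,f']=\sum_{x\ne y}F_{xy}F'_{xy}+\tau\sum_yF_{yy}F'_{yy}$. These formulas give
$$[f,\Omega_{ij}f]=\sum_{l\ne i,j}(F_{il}-F_{jl})^2+\tau(F_{ii}-F_{ij})^2+\tau(F_{jj}-F_{ij})^2.$$
By (10) and Lemma 11 with $t=\tau-1\in\{1,2\}$,
$$[f,\Delta_cf]=\sum_y\Big(\mathcal E(F_{\cdot y})+(\tau-1)\Gamma_y(F_{\cdot y})\Big)\ge\gamma_1(c)[f,f].$$
The operator $\Delta_c$ is real and self-adjoint on $W\subset L^2(X)$. Applying this bound to its real eigenvectors proves the lemma. ∎

*Proof of Theorem 10.* Apply Theorem 4 with $a=c$, $b=(1+\tau)c$ and $\lambda=\gamma_1(c)$. Its hypotheses hold by [CLR] and Lemma 12. By (9), $\Delta_c\ge\gamma_1(c)$ on $L_0^2(X)$. On linear forms in $\eta$, the operator $\Delta_c$ equals $\sum c_{ij}(I-S_{ij})$, so this value is attained. ∎

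*Proof of Theorem C.* Partition $[n]$ into blocks $I_p$ of sizes $d_p$. The map $Z\mapsto(\sum_{i\in I_p}Z_i)_p$ sends $X$ onto $\mathcal F$ and preserves the invariant probability measures. Since $G$ is compact, the nonnegative Laplacian of $(\mathcal F,x)$ acts on pulled-back functions as
$$4\beta\sum_{p<q}x_{pq}^{-1}\sum_{i\in I_p,\,j\in I_q}\Omega_{ij}.$$

Put $c_{ij}=x_{pq}^{-1}$ between distinct blocks $I_p$ and $I_q$, and $c_{ij}=t$ within each block. Pulled-back functions are killed by $\Omega_{ij}$ when $i,j$ lie in the same block. So the Laplacian is a restriction of $4\beta\Delta_c$, for every $t\ge0$. Theorem 10 gives $\lambda_1(\mathcal F,x)\ge4\beta\gamma_1(c)$.

The one-particle operator preserves the space of block-constant vectors and its orthogonal complement. On that complement it is at least $t$. For large $t$, therefore, $\gamma_1(c)$ is attained by a block-constant vector $(h_p)$. Then $4\beta\gamma_1(c)$ equals the expression in Theorem C. The function $\sum_ph_p\eta(I_p)$ descends to $\mathcal F$ and is an eigenfunction with this eigenvalue. ∎

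**Matrix Dirichlet processes.** Li's first model with $d\times d$ matrices, rates $A_{pq}$ and positive integer parameters $a_p$ is an image of the complex operator above, with $d_p=a_p+d-1$ and $x_{pq}^{-1}=A_{pq}/2$ [Li, §4.2.1]. Our proof allows zero rates, and the eigenfunction just found descends to that image. Its gap is therefore exactly that of the finite chain jumping from $p$ to $q$ at rate $2A_{pq}(a_q+d-1)$.
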